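# Real quadratic fields, modular symbols, and a conjecture of Iwasawa

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finite abelian extension of a real quadratic field, and suppose that $K$ has a real place. We prove that the cyclotomic $\mathbf Z_2$-extension of $K$ has $\mu$-invariant zero, as Iwasawa conjectured. We prove the same for every number field of degree at most four. The proof descends Kato's zeta elements modulo $4$ to the real cyclotomic tower, and detects them by pairing with Tate curves near a cusp.

## 1. Introduction

**1.1.** Let $K$ be a number field and $p$ a prime. Write $K_n$ for the $n$th layer of the cyclotomic $\mathbf Z_p$-extension $K_\infty/K$, and $h_n$ for its class number. Iwasawa showed that
$$\operatorname{ord}_p h_n=\mu p^n+\lambda n+\nu\qquad(n\gg0),$$
and conjectured that $\mu=0$ [Iw].

When $K$ is abelian over a totally real field $F$, this is a question about special values. The zeta function of $K_n$ is a product of Hecke $L$-functions of $F$. Its leading coefficient at $s=0$ is $-h_nR_n/w_n$, where $R_n$ is the regulator and $w_n$ counts the roots of unity. So the conjecture says that these values, with regulators removed, have no systematic divisibility by $p$.

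Cone decompositions evaluate the critical values exactly, and Satake's formula expresses them as intersection numbers on cusp resolutions (see [GS]). For $F\ne\mathbf Q$, however, these formulas have not yielded the conjecture. Moreover, if $K$ has a real place, the values in question are not critical.

For example, let $F=\mathbf Q(\sqrt{229})$. Its Hilbert class field is the splitting field of $x^3-4x-1$, a totally real field with Galois group $S_3$. Our result applies to this field, and to every ray class field of $F$ whose modulus omits at least one infinite place.

**1.2.** Ferrero and Washington [FW] proved the conjecture for abelian extensions of $\mathbf Q$, and Sinnott [Si] found a second proof using rational functions. Iwasawa [Iw] showed that it is inherited by Galois $p$-extensions, provided the base is totally imaginary when $p=2$. At $p=2$ these results do not reach the fields in our example.

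Two recent papers are closer to this one. He and Yan [HY] prove that the analytic $\mu$-invariants of residually irreducible weight two newforms of trivial character vanish at $p=2,3$, in the ordinary and $a_p=0$ cases. Their proof uses the congruence subgroup property. Burungale and Tian [BT] bound $\mu$-invariants of fine Selmer groups at $2$ by indices of zeta elements. Our Proposition 1 is a variant of the nonvanishing in [HY], and Proposition 4 is a residual Euler system bound. We prove both in the form we need.

**1.3.** We prove Iwasawa's conjecture at $p=2$ for every abelian extension of a real quadratic field that has a real place, and for every field of degree at most four (Theorem 1). We do not treat odd $p$. Nor do we treat general totally imaginary extensions of $F$, which correspond to the critical values; see §8.3.

The starting point is that signs disappear modulo $2$. Twisting by a quadratic character gives any character of $F$ mixed signature without changing its reduction, and the twist defines a modular form of weight one.

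Kato's classes can therefore be used, but they live over $\mathbf Q(\mu_{2^\infty})$. When complex conjugation acts trivially modulo $2$, as it does here, their corestrictions to the real subfield vanish modulo $2$. We instead construct classes that are *invariant* under conjugation modulo $4$, and descend them. Working modulo $4$ also controls their signs at the real places.

In §3 we show that a non-Eisenstein modular symbol in characteristic $2$ cannot vanish on $\mathbf Z[1/2]$. In §§4–5 we identify the local invariants of Kato's classes with such symbols. The descent is carried out in §6, and §7 deduces that a Selmer group is finite. The application to class groups is in §8.

## 2. Notation and statement of the main result

**2.1.** Let $E/\mathbf Q_2$ be a finite extension, which we enlarge when convenient. Let $O$ be its ring of integers, $\varpi$ a uniformizer, and $k$ the residue field. Fix an isomorphism $\overline{\mathbf Q}_2\simeq\mathbf C$. Put $G=\operatorname{Gal}(\overline{\mathbf Q}/\mathbf Q)$, and let $c\in G$ be complex conjugation.

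From now on $p=2$. Thus $\mathbf Q_\infty=\mathbf Q(\mu_{2^\infty})^+$, and $\Omega=k[[\operatorname{Gal}(\mathbf Q_\infty/\mathbf Q)]]$ is a discrete valuation ring.

For a number field $K$ and a finite Galois module $B$ over $k$, let $H^1_0(K_\infty,B)$ be the group of classes that are trivial at every finite place. Let $\operatorname{Sha}(K_\infty,B)$ be the subgroup of classes that are also trivial at every real place.

**Lemma 1.**

1. *We have $\mu(K)=0$ if and only if $\operatorname{Sha}(K_\infty,k)$ is finite.*
2. *If $B'\subset B$, then $H^1_0(K_\infty,B')$ has finite index in the inverse image of $H^1_0(K_\infty,B)$.*
3. *If $K/\mathbf Q$ is abelian and $\chi\colon G\to k^\times$ is a character, then $H^1_0(K_\infty,\chi)$ is finite.*

*Proof.* The field $K_\infty$ has finitely many places over each prime. At odd places its residue fields have no $2$-extensions, so unramified classes are trivial there.

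For (1), the condition $\mu=0$ says that the maximal unramified elementary abelian $2$-extension of $K_\infty$ is finite. Requiring the places over $2$ to split changes this extension by a finite amount.

For (2), each local kernel of $H^1(B')\to H^1(B)$ is finite. It is zero at odd places where $B$ is unramified.

For (3), restrict to a totally imaginary abelian field containing $K$ and trivializing $\chi$. Restriction has finite kernel, so the claim follows from (1) and [FW]. ∎

**2.2.** Let $\rho\colon G\to GL_2(O)$ be continuous, with $\det\rho(c)=-1$. Let $A=(O/4)^2$ be its reduction modulo $4$, and put $W=A[\varpi]$. We always assume that $W$ is absolutely irreducible. Then $A$ has no nonzero submodule or quotient on which $G$ acts through an abelian group. Define
$$\operatorname{Sel}(A)=\{s\in H^1_0(\mathbf Q_\infty,W)\mid s\text{ maps to }0\text{ in }H^1(\mathbf Q_{\infty,v},A)\text{ for every real }v\}.$$

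**Definition 1.** We call $\rho$ *modular modulo $4$* if $A$ embeds as an $O[G]$-module in $J_1(N)[4]\otimes O[D]$ for some $N$. Here $D=\operatorname{Gal}(\mathbf Q(\mu_{2^e})/\mathbf Q)$, with $e\ge2$ and $2^e\mid N$.

**Lemma 2.** *If $\rho$ is attached to a newform of weight one or two, then $\rho$ is modular modulo $4$.*

*Proof.* All stable lattices in $\rho\otimes E$ are homothetic. In weight two, $\rho$ is therefore a saturated sublattice of the Tate module of some $J_1(N)$, tensored with $O$.

In weight one, let $M$ be the odd part of the level. The form defines a point of the $2$-adic Hecke algebra of tame level $K_1(M)$ [Pan, §1]. Every point of this algebra with irreducible Galois representation has a nonzero eigenspace in the completed $H^1$ of modular curves. This is proved in [Pan, §6.3], and the restrictions made there at $p=2$ are removed in [PT, §7].

The eigenspace is isotypic for $G$. After replacing the form by its complex conjugate if necessary, it contains a cyclotomic twist of $\rho$. Saturate this lattice and reduce it modulo $4$. We obtain an embedding of a cyclotomic twist of $A$ in $H^1(Y_e,O/4)$, where $Y_e$ is the curve of level $K_1(M)K(2^e)$ and $e$ is large.

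Put $N=4^eM$. There is a map $Y_1(N)\times\operatorname{Spec}\mathbf Q(\mu_{2^e})\to Y_e$ that on each geometric component is a quotient by diamond operators. The group $G$ acts through an abelian group on the kernel of pullback, and also on the cohomology contributed by the cusps. Hence our module embeds in $H^1(X_1(N),O/4)\otimes O[D]$. Finally, cyclotomic twists modulo $4$ are absorbed by $O[D]$. ∎

**2.3.** We can now state our results.

**Theorem 1.** *The cyclotomic $\mathbf Z_2$-extension of $K$ has $\mu=0$ in each of the following cases:*

1. *$K$ is a finite abelian extension of a real quadratic field and has a real place;*
2. *$[K:\mathbf Q]\le4$.*

It is a consequence of the following.

**Theorem 2.** *If $\rho$ is modular modulo $4$, then $\operatorname{Sel}(A)$ is finite.*

## 3. Modular symbols in characteristic two

**3.1.** A *symbol* is a function $\varphi\{x,y\}$ on pairs of points of $\mathbf P^1(\mathbf Q)$ such that $\varphi\{x,y\}+\varphi\{y,z\}=\varphi\{x,z\}$. In this section symbols take values in $\bar k$. We put $(\varphi|g)\{x,y\}=\varphi\{gx,gy\}$.

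Let $M$ be odd and let $\varepsilon$ be a character modulo $M$, viewed on $\Gamma_0(M)$ through the lower right entry. For $\Delta\subset\Gamma_0(M)$, let $\mathcal M(\Delta)$ be the space of symbols with $\varphi|\gamma=\varepsilon(\gamma)\varphi$ for all $\gamma\in\Delta$.

Let $\mathcal N$ be the space of symbols that vanish whenever $x,y\in\mathbf Z[1/2]$. It is stable under the upper triangular matrices in $GL_2(\mathbf Z[1/2])$.

**Proposition 1.** *Let $\varphi\in\mathcal M(\Gamma_0(2^eM))\cap\mathcal N$. Suppose that $T_\ell\varphi=a\varphi$ with $a\neq0$, for some prime $\ell\equiv1\bmod 2^eM$. Then $\varphi=0$.*

**3.2.** *Proof.* Suppose $\varphi\ne0$. We may take $e\ge1$.

We first reduce to $e=1$, by an argument of Paškūnas [Pas]. Put $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\varphi_1=\varphi|\left(\begin{smallmatrix}1&0\\0&2^e\end{smallmatrix}\right)$. Then $\varphi_1\in\mathcal M(\Gamma_0(M)\cap\Gamma^0(2^e))$, where $\Gamma^0(n)$ consists of the matrices with upper right entry divisible by $n$. We have
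$$\Gamma_0(2M)=\bigcup_j\bigl(\Gamma_0(2M)\cap\Gamma^0(2^e)\bigr)u^j.$$
So the span of the symbols $\varphi_1|u^j$ is stable under $\Gamma_0(2M)$. After twisting by $\varepsilon^{-1}$, this action factors through a finite $2$-group, and hence has a nonzero fixed vector.

This vector lies in $\mathcal M(\Gamma_0(2M))\cap\mathcal N$. It has $T_\ell$-eigenvalue $a$, because $\ell\equiv1\bmod2^e$. The space of all such symbols is finite dimensional, and is stable under
$$U\varphi=\varphi|\left(\begin{smallmatrix}1&0\\0&2\end{smallmatrix}\right)+\varphi|\left(\begin{smallmatrix}1&1\\0&2\end{smallmatrix}\right).$$
We may therefore assume that $e=1$ and $U\varphi=\alpha\varphi$.

Choose integers $b,d$ with $2d-bM=1$, and put
$$w=\begin{pmatrix}2&b\\2M&2d\end{pmatrix},\qquad t=\begin{pmatrix}2&0\\0&1\end{pmatrix},\qquad\varphi'=\varphi|w.$$
Then $w\in\Gamma_0(M)t$ and $w^2\in2\Gamma_0(2M)$. We claim that $\varphi'\in\mathcal N$. Below, the $\epsilon_i$ denote nonzero constants.

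The $\varepsilon$-trace of $\varphi|\left(\begin{smallmatrix}1&0\\0&2\end{smallmatrix}\right)$ to $\Gamma_0(M)$ is
$$\psi=\alpha\varphi+\epsilon_1\varphi'\in\mathcal M(\Gamma_0(M)).$$
In particular $\varphi'\in\mathcal M(\Gamma_0(2M))$. The relation $\psi|w=\epsilon_2\psi|t$ reads
$$\alpha\varphi'+\epsilon_3\varphi=\epsilon_2(\alpha\varphi|t+\epsilon_1\varphi'|t).$$
Hence there is a constant $\alpha'$ such that
$$\varphi'\{2x,2y\}=\alpha'\varphi'\{x,y\}\qquad(x,y\in\mathbf Z[1/2]).$$
If $\alpha'=0$, this is the claim. Otherwise we iterate until $x$ and $y$ are integers. There $\varphi'$ vanishes, since it is invariant under $u$.

**3.3.** Let $\mathcal G\subset SL_2(\mathbf Z[1/2])$ be the group of matrices congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo $M$. By the theorem of Vaserstein [Va, Li], it is generated by the matrices
$$\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\Mx&1\end{pmatrix}\qquad(x\in\mathbf Z[1/2]).$$

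If $g\in\mathcal G$, then $g\infty$ has denominator divisible by $M$. So either $g\infty$ or $wg\infty$ has denominator divisible by $2M$. It follows that $g=\gamma\beta$ or $g=w^{-1}\gamma\beta$, where $\gamma\in\Gamma_0(2M)$ and $\beta$ is upper triangular in $GL_2(\mathbf Z[1/2])$. Since $\varphi$ and $\varphi'$ lie in $\mathcal N$, we get $\varphi|g\in\mathcal N$ for all $g\in\mathcal G$.

Now consider the set of $h\in\mathcal G$ such that $\varphi\{g0,gh0\}=0$ for all $g\in\mathcal G$. It is a subgroup. It contains the upper generators by what we just proved, and it contains the lower ones because they fix $0$. Hence it is all of $\mathcal G$.

Thus $x\mapsto\varphi\{0,x\}$ is a function on the cusps of $\Gamma_1(2M)$. On such functions $T_\ell$ acts by $\ell+1=0$. This contradicts $a\neq0$. ∎

## 4. Zeta elements

**4.1.** Fix $\rho$, $N$ and $D$ as in Definition 1. Let $m$ denote either $1$ or a prime $\ell\equiv1\bmod N$. For a finitely generated $O$-module $B$ with $G$-action unramified outside $N$, put
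$$\mathbf H_m(B)=\varprojlim_n H^1\bigl(\mathbf Q(\mu_{2^n},\sqrt m),B(1)\bigr),$$
where ramification is allowed only at $Nm\infty$. Put $\mathbf H_m(B\otimes E)=\mathbf H_m(B)\otimes E$. We write $\sigma_b$ for the automorphism raising roots of unity to the $b$th power.

Let $W^*=\operatorname{Hom}(W,k)$. For every lattice $B$ used below, all composition factors of $B/\varpi$ are $W^*$, so $B/\varpi$ has no invariants over abelian fields. Consequently:

- $\mathbf H_m$ is left exact on these lattices, and $\mathbf H_m(B)$ is torsion-free over $O$;
- $\mathbf H_1(B)/\varpi$ embeds in $\mathbf H_1(B/\varpi)$, which is torsion-free over $k[[1+4\mathbf Z_2]]$.

**4.2.** We use the model of $X_1(N)$ that classifies embeddings of $\mu_N$, so that the cusp $\infty$ is rational. The Fricke involution identifies it with the model in [Ka]. Under this identification Kato's conjugate form $f^*$ becomes $f$.

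For a weight two newform $f=\sum a_jq^j$, let $V_f$ be its two dimensional part of $H^1$, with coefficients in $E$. Put $\omega_f=f\,dq/q$, which we also view in $V_f\otimes\mathbf C$. For $\delta\in V_f\otimes\mathbf C$, let $\delta^\pm=(\delta\pm c\delta)/2$.

Let $z\in\mathbf H_m(V_f)$. At level $n$ its dual exponential is $\beta_n\omega_f$, with $\beta_n\in\mathbf Q(\mu_{2^n},\sqrt m)\otimes E$. For a character $\chi$ of the Galois group of this field, define
$$z[\chi]=\sum_\sigma\chi(\sigma)\sigma(\beta_n)\,\omega_f^{\pm},\qquad\pm=\chi(-1).$$
Let $L_{(r)}(f,\chi,s)=\sum_{(j,r)=1}a_j\chi(j)j^{-s}$. We need two results of Kato, both valid at $p=2$.

**(K1)** [Ka, Theorem 12.5(1)]. There is a unique linear map $z_f\colon V_f\to\mathbf H_1(V_f)$ with
$$z_f(\delta)[\chi]=L_{(2)}(f,\chi,1)\,\delta^\pm.$$
The uniqueness, applied to $f$ and to its twist by $\mathbf Q(\sqrt\ell)$, shows that every $z\in\mathbf H_m(V_f)$ is determined by its values $z[\chi]$.

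**(K2)** [Ka, Theorems 5.6, 9.6, 13.6 and §8]. Fix an integer $t>1$ with $t\equiv1\bmod 6N$, and assume $(m,t)=1$. To each $\xi\in SL_2(\mathbf Z)$ are attached elements
$$\delta(\xi)\in H^1(Y_1(N),\mathbf Z),\qquad z_m(\xi)\in\mathbf H_m\bigl(H^1(Y_1(N),O)\bigr).$$
The $\delta(\xi)$ generate $H^1(Y_1(N),\mathbf Z)$. After any projection to $V_f$ given by degeneracy maps,
$$z_m(\xi)[\chi]=(t^2-t\bar\chi(t))^2\,L_{(Nm)}(f,\chi,1)\,\delta(\xi)^\pm.\tag{1}$$

**4.3.** Let $H$ be the localization of $H^1(Y_1(N),O)$ at the maximal ideal attached to $W^*$, in the Hecke algebra away from $N$. This ideal is not Eisenstein. So $H$ is also a direct summand of $H^1(X_1(N),O)$, and
$$H\otimes E=\bigoplus_fV_f\otimes U_f,$$
where the $U_f$ are multiplicity spaces.

By (K1) and (K2), the assignment $\delta(\xi)\mapsto z_m(\xi)$ defines a linear map $z_m\colon H\to\mathbf H_m(H)$. It has the form $\bigoplus z_{f,m}\otimes1$, where $z_{f,m}\colon V_f\to\mathbf H_m(V_f)$ is characterized by (1). Comparing values at characters gives three relations:
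$$c\,z_m(\delta)=z_m(c\delta),\tag{2}$$
$$\operatorname{cor}z_\ell(\delta)=(1-\ell^{-1}T_\ell\sigma_\ell^{-1}+\ell^{-1}\sigma_\ell^{-2})\,z_1(\delta),\tag{3}$$
$$z_{f,1}=B_f\,z_f.\tag{4}$$
Here $B_f\in O[[\mathbf Z_2^\times]]$ is $(t^2-t\sigma_t)^2$ times the Euler factors at the odd primes dividing $N$. Modulo $\varpi$, each factor is a nonzero polynomial in an element of infinite order. So $B_f$ has nonzero image in $\Omega$.

## 5. Points near the cusp

**5.1.** We now show that zeta elements are not divisible by $\varpi$. Recovering modular symbols by pairing Kato's classes with local points goes back to Kurihara [Ku]. We take our points from the Tate curve, which avoids any hypothesis on the reduction at $2$.

**Proposition 2.** *Let $T\subset V_f$ be a stable lattice with reduction $W^*$, and let $\delta\in T\setminus\varpi T$. Then $z_{f,1}(\delta)\notin\varpi\mathbf H_1(T)$.*

*Proof.* In $k[[\mathbf Z_2^\times]]$, the square of $B_f$ is a nonzero element of $k[[1+4\mathbf Z_2]]$. So $B_f$ acts injectively on $\mathbf H_1(T)/\varpi$. By (4), it suffices to prove the statement for $z_f(\delta)$.

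Let $N'$ be four times the level of $f$, and let $\varepsilon$ be the character of $f$. Put $X=X_1(N')$ and
$$\omega=\sum_{j\text{ odd}}a_jq^j\,\frac{dq}q.$$
This differential is a linear combination of the pullbacks of $\omega_f$ under $\tau\mapsto\tau,2\tau,4\tau$. These maps are defined over $\mathbf Q$. The same combination therefore embeds $V_f$ in $H^1(X,E)$, compatibly with all realizations, and sends $\omega_f$ to $\omega$. Stable lattices are homothetic and $z_f$ is linear, so we may assume
$$T=V_f\cap H^1(X,O).$$

The space $V_f\otimes\mathbf C$ is spanned by $\omega$ and $c\omega$. We regard its elements as symbols, by
$$\omega\{x,y\}=\int_x^y\omega,\qquad(c\omega)\{x,y\}=\omega\{-x,-y\}.$$

There is a prime $\ell\equiv1\bmod N'$ for which $a_\ell$ is a unit. Otherwise every element of $\operatorname{Gal}(\overline{\mathbf Q}/\mathbf Q(\mu_{N'}))$ would have trace $0$ and determinant $1$ on $W^*$. This normal subgroup would then act through a $2$-group, hence trivially, and $W^*$ would be abelian.

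For this $\ell$, the operator $T_\ell-1-\ell$ takes paths between cusps to closed cycles. It acts on $\delta$ by a unit. So the symbol $\delta$ takes values in $O$, and its reduction $\varphi$ is nonzero. The reduction of $\varepsilon$ has odd conductor, so Proposition 1 applies and gives
$$\varphi\notin\mathcal N.\tag{5}$$

**5.2.** Let $\zeta=e^{2\pi i/2^n}$, and let $\beta\omega$ be the dual exponential of $z_f(\delta)$ at level $n$. For an integer $a$, expand the function $b\mapsto\zeta^{ab}$ on $(\mathbf Z/2^n)^\times$ in characters, and apply (K1). The even and odd parts of $\sum_{j\text{ odd}}a_j\zeta^{aj}/j$, as a function of $a$, are $\omega^\pm\{\infty,a/2^n\}$. We obtain
$$\operatorname{Tr}(\zeta^a\beta)=\sum_\pm\frac{\delta^\pm}{\omega^\pm}\,\omega^\pm\{\infty,a/2^n\}=\delta\{\infty,a/2^n\}.\tag{6}$$
Here $\delta^\pm/\omega^\pm$ is the ratio of two vectors in a line.

Let $\mathfrak m$ be the maximal ideal of $\mathbf Z_2[\zeta]$. The curve $X$ has a smooth model over $\mathbf Z$ whose completion at $\infty$ is $\operatorname{Spf}\mathbf Z[[q]]$, with coordinate given by the Tate curve [DI, §§9.3, 12.3]. Each $x\in\mathfrak m$ thus defines a point $P_x\in X(\mathbf Q_2(\zeta))$.

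By the Néron mapping property, this formal disc maps to the formal group of the Néron model of the Jacobian. Hence
$$\log_\omega(P_x-\infty)=\sum_{j\text{ odd}}\frac{a_j}jx^j.$$
If $x\in\mathfrak m^r$, the right side is congruent to $x$ modulo $\mathfrak m^{r+1}\otimes O$. These logarithms therefore span $\mathfrak m\otimes_{\mathbf Z_2}O$ over $O$.

Suppose that $z_f(\delta)\in\varpi\mathbf H_1(T)$. Then its local Tate pairing with the Kummer class of $P_x-\infty$ lies in $\varpi O$. By [BK, §3], this pairing is
$$\pm\operatorname{Tr}\bigl(\beta\log_\omega(P_x-\infty)\bigr).$$
Thus $\operatorname{Tr}(\beta y)\in\varpi O$ for every $y\in\mathfrak m$. Take $y=\zeta^a-1$. By (6), we get $\varphi\{0,a/2^n\}=0$ for all $a$ and $n$. This contradicts (5). ∎

## 6. Descent to the real tower

**6.1.** Put $\mathcal H=H\otimes O[D]$ and $A^\vee=\operatorname{Hom}(A,O/4)$. Dualizing Definition 1 gives a surjection
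$$\pi\colon\mathcal H\to A^\vee.$$

We have $\mathbf H_m(\mathcal H)=\mathbf H_m(H)\otimes O[D]$, so $z_m$ extends to $\mathcal H$. Relations (2) and (3) still hold, the latter because $\ell\equiv1\bmod N$. Write
$$\mathcal H\otimes E=\bigoplus_{i\in I}V_i\otimes U_i,$$
where $i$ runs over pairs $(f,\psi)$ with $\psi$ a character of $D$, and $V_i=V_f\otimes\psi$. The map $z_m$ acts on the factors $V_i$ and is the identity on the $U_i$.

**Proposition 3.** *There is $\delta\in\mathcal H$ such that every $\pi z_m(\delta)$ is fixed by $c$, and $\pi z_1(\delta)$ has nonzero image in $\mathbf H_1(W^*)$.*

The map $\pi$ need not lift to characteristic zero, so Proposition 2 does not apply directly. We pass through a lattice of rank two over a Hecke algebra, in the spirit of the zeta morphisms of [FK, Na].

**6.2.** *Proof.* Let $\mathcal A$ be the image of $O[G]$ in $\operatorname{End}\mathcal H$. Its only simple module is $W^*$. Lifting matrix units gives $\mathcal A=M_2(R)$, where $R$ is local with residue field $k$. Let $e$ be the first diagonal matrix unit. Each $eV_i$ is a line, so $R\subset E^I$.

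Put
$$R'=\{r\in E^I\mid r\mathcal H\subset\mathcal H\},\qquad L=R'^{\,2}.$$
Then $R'$ is an order in $O^I$ containing $R$. The algebra $\mathcal A$ acts on $L$, and $L\otimes E\simeq\bigoplus V_i$. So $z_1$ is defined on $L\otimes E$.

For $h\in e\mathcal H$, let $u_h\colon L\to\mathcal H$ be the $R'$-linear and $\mathcal A$-linear map sending $(1,0)$ to $h$. On each summand it has the form $v\mapsto v\otimes u$, so it commutes with $z_1$.

Let $h$ run through an $O$-basis of $e\mathcal H$. The maps $u_h$ then embed $L$ in a power of $\mathcal H$. The cokernel is torsion-free, by the definition of $R'$. Since $z_1(\mathcal H)\subset\mathbf H_1(\mathcal H)$, §4.1 gives
$$z_1(L)\subset\mathbf H_1(L).\tag{7}$$

Let $\bar\pi\colon\mathcal H\to W^*$ be the reduction of $\pi$, and let $\xi\colon e\mathcal H\to eW^*\simeq k$ be its restriction. The $R'$-module generated by $\xi$ in $\operatorname{Hom}_O(e\mathcal H,k)$ has finite length. It contains a simple submodule, spanned by $\xi\circ r_0$ for some $r_0\in R'$. The ring $R'$ acts on this submodule by $r\mapsto r_i\bmod\varpi$, for some $i\in I$.

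Choose $h_0$ with $\xi(r_0h_0)=1$, and put $h=r_0h_0$. Then $\xi(rh)=r_i\bmod\varpi$ for all $r\in R'$. In other words,
$$\bar\pi u_h\ \text{ is the composite }\ L\to T_i\to T_i/\varpi,\tag{8}$$
where $T_i=O^2$ is the image of $L$ in $V_i$.

**6.3.** The ring $R$ acts on $A^\vee$ through a surjection $R\to O/4$. Let $\mathfrak a$ be its kernel, so that $A^\vee\simeq(R/\mathfrak a)^2$ as $\mathcal A$-modules.

Since $\rho$ is odd, $A^\vee$ contains a primitive vector fixed by $c$. Lift it to $v\in R^2\subset L$, and put $\delta=u_h(v)$. Then $c\delta-\delta\in\mathfrak a\mathcal H$. The maps $z_m$ are $R$-linear, and $\pi$ kills $\mathfrak a\mathcal H$. So (2) shows that $\pi z_m(\delta)$ is fixed by $c$.

Let $v_i\in T_i$ be the image of $v$. It is primitive. By (7) and (8), the class $\bar\pi z_1(\delta)$ is the reduction of $z_1(v_i)\in\mathbf H_1(T_i)$. Twisting by $\psi$ has no effect over $\mathbf Q(\mu_{2^\infty})$, so this reduction is nonzero by Proposition 2. ∎

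**6.4.** The module $A^\vee(1)$ has no invariants over abelian fields. So restriction identifies its $H^1$ over $\mathbf Q(\mu_{2^n})^+(\sqrt m)$ with the $c$-invariants of its $H^1$ over $\mathbf Q(\mu_{2^n},\sqrt m)$. These identifications commute with corestriction.

The classes $\pi z_m(\delta)$ therefore descend to the real towers. Let
$$x_m\in\varprojlim_nH^1\bigl(\mathbf Q(\mu_{2^n})^+(\sqrt m),W^*\bigr)$$
be the reductions of the descended classes. Put
$$\mathcal L=\ker\bigl(H^1(\mathbf R,W)\to H^1(\mathbf R,A)\bigr).$$
Then:

**(a)** $x_1\ne0$.

**(b)** $\operatorname{cor}x_\ell=P_\ell x_1$ for a nonzero $P_\ell\in\Omega$.

**(c)** At every real place, $x_\ell$ lies in the annihilator $\mathcal L^\perp$.

Property (a) is Proposition 3. Property (b) follows from (3), since $T_\ell\in R$ by the Eichler–Shimura relation. Property (c) holds because $x_\ell$ lifts to $A^\vee(1)$, and $A^\vee(1)\to W^*$ is dual to $W\to A$.

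## 7. Norms from quadratic extensions

**7.1.** The next argument is a version of Kolyvagin's [Ko]. It uses only quadratic extensions, and it needs no hypothesis on the image of $G$ beyond absolute irreducibility.

**Proposition 4.** *Suppose that classes satisfying (a)–(c) exist for all but finitely many primes $\ell\equiv1\bmod N$. Then $\operatorname{Sel}(A)$ is finite.*

*Proof.* Let $S$ consist of $\infty$ and the primes dividing $N$. Let $\kappa\colon G_S\to\Omega^\times$ be the inverse of the tautological character, and put
$$\mathbf T=W^*\otimes\Omega(\kappa),\qquad\mathbf T'=W\otimes\Omega(\kappa^{-1}).$$
There is a perfect invariant pairing $\langle\ ,\ \rangle\colon\mathbf T\times\mathbf T'\to\Omega$. Both $H^1(G_S,\mathbf T)$ and $H^1(G_S,\mathbf T')$ are torsion-free. By Shapiro's lemma, $x=x_1$ is an element of the former.

Let $\mathcal K$ be the fraction field of $\Omega$, and let $\mathfrak n$ be its maximal ideal. Shapiro's lemma also embeds $\operatorname{Sel}(A)$ in $H^1(G_S,\mathbf T'\otimes\mathcal K/\Omega)$. The $\mathfrak n^j$-torsion of this last group is the finite group $H^1(G_S,\mathbf T'/\mathfrak n^j)$.

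Suppose that $\operatorname{Sel}(A)$ is infinite. Then it contains a copy of $\mathcal K/\Omega$. Passing to the limit, we obtain a nonzero $y\in H^1(G_S,\mathbf T')$ with $y\otimes\mathcal K/\Omega\subset\operatorname{Sel}(A)$.

For each place $v$, the map
$$H^1(\mathbf Q_v,\mathbf T')\otimes\mathcal K/\Omega\to H^1(\mathbf Q_v,\mathbf T'\otimes\mathcal K/\Omega)$$
is injective. So $y$ is locally torsion at the finite places of $S$, and lies in $\mathcal L\otimes\Omega$ at $\infty$. Replacing $y$ by a nonzero multiple, we may assume that it is trivial at the finite places of $S$. Fix cocycles representing $x$ and $y$.

**7.2.** Let $\mathcal U\subset G_S$ be the open normal subgroup fixing $W$ and $\mu_N$. Take a prime $\ell$ with Frobenius $\phi\in\mathcal U$ for which $x_\ell$ exists, and write $P=P_\ell$. Let $\eta\colon G\to\mathbf F_2$ cut out $\mathbf Q(\sqrt\ell)$.

By Shapiro's lemma, $x_\ell$ is a class with values in $\mathbf T\oplus\epsilon\mathbf T$. Here $\epsilon^2=0$, and $g$ acts by $g(1+\eta(g)\epsilon)$. By (b), we can represent $x_\ell$ by a cocycle $Px+\epsilon b$. The cocycle relation gives
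$$b(gg')=b(g)+g\,b(g')+\eta(g)P\,g\,x(g').\tag{9}$$
Thus $b$ is a cocycle modulo $P$.

On inertia at $\ell$, the function $b$ is a homomorphism to a group of exponent $2$. Let $\sigma$ lift a generator of tame inertia. Then $\sigma'=\phi\sigma\phi^{-1}$ has $b(\sigma')=b(\sigma)$ and $\eta(\sigma')=1$. Applying (9) to $\phi\sigma=\sigma'\phi$, we find
$$(\kappa(\phi)-1)\,b(\sigma)=P\,x(\phi).\tag{10}$$

Now consider $b\cup y\in H^2(\mathbf Q,\Omega/P)$. Its local invariants vanish at the finite places of $S$ by the choice of $y$. They vanish at $\infty$ by (c), and outside $S\cup\{\ell\}$ because both classes are unramified. By global reciprocity the invariant at $\ell$ vanishes as well.

Since $y$ is unramified at $\ell$, this invariant is $\langle b(\sigma),y(\phi)\rangle\bmod P$. Combining this with (10) and cancelling $P$, we obtain
$$\langle x(\phi),y(\phi)\rangle\in(\kappa(\phi)-1)\Omega.\tag{11}$$

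**7.3.** By Chebotarev's theorem, such elements $\phi$ are dense in $\mathcal U$. Put $\mathcal U_\infty=\mathcal U\cap\ker\kappa$. Taking limits in (11) gives $\langle x(g),y(g)\rangle=0$ for all $g\in\mathcal U_\infty$.

On $\mathcal U_\infty$, the cocycles $x$ and $y$ are $G_S$-equivariant homomorphisms. Hence
$$\langle x(g),y(g')\rangle+\langle x(g'),y(g)\rangle=0\qquad(g,g'\in\mathcal U_\infty).$$
Choose $\gamma\in\mathcal U$ with $u=\kappa(\gamma)\ne1$. Replacing $g$ by $\gamma g\gamma^{-1}$ multiplies the first term by $u$ and the second by $u^{-1}$. Since $u\ne u^{-1}$, both terms vanish.

So $x(\mathcal U_\infty)$ and $y(\mathcal U_\infty)$ span orthogonal $G_S$-stable subspaces of $\mathbf T\otimes\mathcal K$ and $\mathbf T'\otimes\mathcal K$. These representations are irreducible, so one of the two cocycles vanishes on $\mathcal U_\infty$.

That cocycle factors through $G_S/\mathcal U_\infty$. In this group $\gamma$ is central, and it acts by the scalar $u^{\pm1}\neq1$. The corresponding class is therefore killed by $u-1$. This is impossible, since $x$ and $y$ are nonzero elements of torsion-free modules. ∎

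Theorem 2 follows from §6.4 and Proposition 4.

## 8. Proof of the main theorem

**8.1.** Let $F$ be real quadratic, with real places $v_1$ and $v_2$. Let $K/F$ be abelian, with a real place over $v_1$. Then complex conjugation at $v_1$ is trivial in $\operatorname{Gal}(K/F)$.

For a finite $k[\operatorname{Gal}(K/F)]$-module $B$, let $\Sigma(B)\subset H^1_0(F_\infty,B)$ consist of the classes that are trivial at all places over $v_1$. By Shapiro's lemma and Lemma 1(1), it suffices to show that $\Sigma(k[\operatorname{Gal}(K/F)])$ is finite.

If $B'\subset B$, then $H^1(\mathbf R,B')\to H^1(\mathbf R,B)$ is injective at $v_1$, because conjugation acts trivially. So by Lemma 1(2), finiteness of $\Sigma(B')$ and $\Sigma(B/B')$ implies finiteness of $\Sigma(B)$. We are reduced to a character $\chi\colon\operatorname{Gal}(K/F)\to k^\times$, which necessarily has odd order.

If $\chi$ is invariant under $\operatorname{Gal}(F/\mathbf Q)$, then it extends to $G$, and Lemma 1(3) applies.

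Otherwise $\operatorname{Ind}_F^{\mathbf Q}\chi$ is absolutely irreducible. Choose $\alpha\in F$ that is positive at $v_1$ and negative at $v_2$, and let $\eta$ be the character of $F(\sqrt\alpha)/F$. Let $\tilde\chi$ be the Teichmüller lift of $\chi$, and put
$$\rho=\operatorname{Ind}_F^{\mathbf Q}(\tilde\chi\eta).$$
This representation is odd. By Hecke's theorem it is attached to a newform of weight one. By Lemma 2 and Theorem 2, $\operatorname{Sel}(A)$ is finite.

Shapiro's lemma identifies $H^1(\mathbf Q_\infty,W)$ with $H^1(F\otimes\mathbf Q_\infty,\chi)$. The algebra $F\otimes\mathbf Q_\infty$ is $F_\infty$, or two copies of it when $F=\mathbf Q(\sqrt2)$. At a place over $v_2$, conjugation acts by $-1$ on $(O/4)(\tilde\chi\eta)$. So the local $H^1$ is $O/2$, and every class coming from the $\varpi$-torsion maps to zero in it.

Thus the definition of $\operatorname{Sel}(A)$ imposes no condition over $v_2$, and $\Sigma(\chi)$ embeds in $\operatorname{Sel}(A)$. This proves Theorem 1(1).

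**8.2.** Let $[K:\mathbf Q]\le4$. Multiply $K$ by copies of $\mathbf Q$ to obtain an étale algebra of degree four, and let $P=k^4$ be its permutation module. We must show that $\operatorname{Sha}(\mathbf Q_\infty,P)$ is finite.

If $G\to S_4\to S_3$ is not surjective, then all composition factors of $P$ are characters. In this case Lemma 1 gives the result.

Suppose that it is surjective. Let $P_0\subset P$ be the vectors with coordinate sum zero, and let $W=P_0/k(1,1,1,1)$. Then $W$ is the absolutely irreducible two dimensional representation of $S_3$.

By Lemma 1, a subgroup of finite index in $\operatorname{Sha}(\mathbf Q_\infty,P)$ lifts to $H^1_0(\mathbf Q_\infty,P_0)$. By the same lemma, the map from this group to $H^1_0(\mathbf Q_\infty,W)$ has finite kernel.

At a real place, the lifted classes lie in the kernel of $H^1(\mathbf R,P_0)\to H^1(\mathbf R,P)$. This kernel is spanned by one class, which is defined over $\mathbf F_2$. Let $\mathcal L_0$ be its image in $H^1(\mathbf R,W)$. It is now enough to find a $\rho$ as in Theorem 2 with residual representation $W$ and with $\mathcal L\supset\mathcal L_0$.

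Let $\alpha$ generate the cubic field attached to $G\to S_3$, and let $\alpha_1,\alpha_2,\alpha_3$ be its conjugates. The elliptic curve
$$C\colon\ y^2=(x-\alpha_1)(x-\alpha_2)(x-\alpha_3)$$
has $C[2]\otimes k\simeq W$. It is modular [BCDT], so Theorem 2 applies to its Tate module.

If the cubic field is complex, then $H^1(\mathbf R,W)=0$ and any $\alpha$ will do. If it is totally real, then $H^1(\mathbf R,W)=W$, and $\mathcal L$ is spanned by $(c-1)C[4]$. This is the line through the imaginary half-period, which is the point $(\alpha_i,0)$ with $\alpha_i$ smallest. We can choose $\alpha$ to be smallest at any prescribed embedding. Hence $\mathcal L$ can be any of the three $\mathbf F_2$-rational lines, and one of these contains $\mathcal L_0$. This completes the proof of Theorem 1. ∎

**8.3.** We close with the case left open. The argument of §8.1 shows that $\Sigma(\chi)$ is finite for every character $\chi$ of $F$ with values in $k^\times$. The places over $v_1$ form one free orbit under $\operatorname{Gal}(F_\infty/F)$. So $H^1_0(F_\infty,\chi)$ has corank at most one over $k[[\operatorname{Gal}(F_\infty/F)]]$. Iwasawa's conjecture at $2$ for the totally imaginary abelian extensions of $F$ amounts to the assertion that this corank is always zero. Our method does not prove this.
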